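\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\MM}{{\mathbf M}}
\newcommand{\kr}{K\"ahler-Ricci }
\newcommand{\ke}{K\"ahler-Einstein }
\newcommand{\wpm}{Weil-Petersson }
\DeclareMathOperator{\Spec}{Spec}
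\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\dd}{div}

\title[Projective Moduli of Fano Fibrations]{Projective Moduli of Fano Fibrations and Complete Shrinking K\"ahler-Ricci Solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we construct the moduli space of K-polystable polarized Fano fibrations, the algebraic objects underlying complete, possibly noncompact, shrinking K\"ahler-Ricci solitons. We prove that, for each Hilbert function and soliton vector field, it is a projective scheme on which the weighted CM class is ample. Finally, we show that the smooth members form a normal quasi-projective variety, locally modeled on a quotient of the equivariant Kuranishi space.
\end{abstract}

\maketitle

\section{Introduction}

Canonical metrics enter moduli theory through positivity. On a family of \ke manifolds the \wpm form is the curvature of the CM line bundle \cite{FS}, and one expects this line bundle to make the moduli space projective once singular limits are added. For Fano varieties this program is now complete. Through the work of many authors, surveyed in \cite{Xu}, K-polystable Fano varieties have a proper moduli space \cite{LXZ} on which the CM line bundle is ample \cite{CP,XZ20}.

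Shrinking \kr solitons are the natural next case. Inoue \cite{In} constructed a complex analytic moduli space of compact smooth solitons, and Blum, Liu, Xu and Zhuang \cite{BLXZ} showed that the corresponding K-semistable Fano varieties form an Artin stack of finite type. Cao, Sun and Zhang \cite{CSZ} introduced a \wpm type metric on the space of compact solitons, by weighting the $L^2$ metric with the soliton potential. They showed that it is well-defined exactly when the automorphisms in the identity component act trivially on the Kuranishi space; see Futaki \cite{Fu} for the related deformation problem. At the other extreme, Ricci-flat K\"ahler cones are singular shrinking solitons, and Odaka \cite{Od24} constructed proper moduli spaces for them.

The solitons which model local singularities of the \kr flow, such as those of \cite{FIK,BCCD}, are typically neither compact nor cones. Sun and Zhang \cite{SZ} proved that every complete shrinking gradient \kr soliton is a \emph{polarized Fano fibration}: it is projective over an affine cone, with relatively ample anticanonical bundle. They also defined K-stability for such objects. Esparza and Zhang \cite{EZ} then proved K-polystability and uniqueness for smooth solitons. See also \cite{HZ} for singular solitons and \cite{Zh26} for weak compactness. A K-moduli space of polarized Fano fibrations is conjectured to exist; see Odaka \cite{Od25}. To our knowledge it has not been constructed beyond the compact and the conical cases.

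In this paper, we construct this moduli space and prove that it is projective. Fix a torus $T$, a vector field $\xi$ in its Lie algebra, and the dimensions $h(\alpha,m)$ of the weight spaces $H^0(X,-mK_X)_\alpha$. We show that the K-semistable polarized Fano fibrations with these data form an Artin stack of finite type. This stack has a projective good moduli space, whose points are the K-polystable fibrations. For a family over a projective curve the weight spaces form vector bundles $\RR_{\alpha,m}$, and we define its \emph{CM degree} to be
\begin{equation}\label{cm}
-\frac1{\W(\xi)}\lim_{m\to\infty}\frac1{m^{n+1}}\sum_\alpha e^{-\xi(\alpha)/m}\deg\RR_{\alpha,m}.
\end{equation}
Here $n=\dim X$ and $\W$ is the weighted volume. The exponential factor plays the role of the weighted volume form in the metric of \cite{CSZ}. We prove that \eqref{cm} is the degree of an ample class on the moduli space; see Theorem~\ref{main}. There is no assumption on the dimension of the base or on the geometry at infinity. Corollary~\ref{local} describes the moduli space near a smooth member.

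We remark that the proof rests on a reduction to the \ke theory of \emph{projective} pairs. On the anticanonical cone of $X$, K-stability becomes a weighted condition whose weight is transcendental and, when $X$ is noncompact, vanishes to infinite order along a face of the moment cone. We approximate this weight by rational functions, each of which is realized by a projective log Fano pair. The dimensions of these pairs tend to infinity, and we do not identify the moduli problem with that of any one of them. Instead we prove a gap theorem (Proposition~\ref{gap}) and a uniform stability inequality (Proposition~\ref{unif}), which carry properness and positivity to the limit.

Several of the ideas have earlier sources. The realization of polynomial weights by fiber bundles is in \cite{AJL}. The approximation of compact solitons by cones is due to Apostolov, Lahdili and Legendre \cite{ALL}; for the effect of changing the Reeb vector see \cite{Li}. Cones over Fano fibrations were used in \cite{HQZ}. Our separatedness argument adapts \cite{LWX,ABHX}, and our semipositivity argument adapts \cite{CP,XZ20}.

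The paper is organized as follows. In Section~\ref{cone} we rewrite the problem on the anticanonical cone and recall the results we need. In Section~\ref{red} we construct the auxiliary log Fano pairs. In Section~\ref{mod} we construct the moduli space and prove that it is proper. Projectivity and the local structure are established in Section~\ref{proj}.

\section{The Anticanonical Cone}\label{cone}

We work over $\C$ and use the terminology of \cite{KM}. Sections~\ref{cone}, \ref{red} and \ref{open} hold verbatim over any algebraically closed extension of $\C$, and we apply them to geometric fibers. Real cocharacters of a torus are viewed as linear functions on its characters.

\subsection{Polarized Fano fibrations}
Following \cite{SZ}, a \emph{polarized Fano fibration} consists of the following data:
\begin{itemize}
\item a klt variety $X$ of dimension $n\ge1$ with an effective action of a torus $T$;
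\item a projective morphism $\pi:X\to Y$ to an affine variety, with $\pi_*\OO_X=\OO_Y$ and $-K_X$ ample over $Y$;
\item a real cocharacter $\xi$ of $T$ which is positive on all nonzero weights of $\OO(Y)$, where we also require $\OO(Y)^T=\C$.
\end{itemize}
The anticanonical ring $R(X)=\bigoplus_{m\ge0}H^0(X,-mK_X)$ is graded by the character lattice $M$ of $\T=T\times\C^*$. We write $\chi=(\alpha,m)$ for its weights and $h(\chi)=\dim R_\chi$ for its Hilbert function. The weighted volume is
\[
\W(\xi)=\lim_{m\to\infty}m^{-n}\sum_\alpha e^{-\xi(\alpha)/m}h(\alpha,m).
\]

A \emph{special test configuration} is a flat, $\Q$-Gorenstein, $T\times\C^*$-equivariant family of polarized Fano fibrations over $\A^1$ with general fiber $X$. Its anticanonical ring is a Rees algebra $\bigoplus_jF^jR\,t^{-j}$. Let $\eta$ be the cocharacter acting on $F^j/F^{j+1}$ with weight $j$. The Futaki invariant is
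\[
\Fut=\frac d{ds}\Big|_{s=0}\log\W(\xi+s\eta),
\]
computed on the central fiber. The fibration is \emph{K-semistable} if $\Fut\ge0$ for all special test configurations. It is \emph{K-polystable} if in addition equality holds only for products.

From now on $T$, $\xi$ and the Hilbert function $h$ of some polarized Fano fibration are fixed. By a \emph{cone} we mean a variety $C=\Spec R$, with $R$ graded by $M$ and of Hilbert function $h$, which has Gorenstein canonical singularities and whose canonical module has a generator $\Omega$ of weight $\chi_0=(0,1)$. A \emph{family of cones} over a scheme is a finitely generated graded algebra $\RR$, with locally free pieces $\RR_\chi$, whose geometric fibers are cones. Its relative canonical module is generated by a line bundle $\Lambda$ on the base, placed in weight $\chi_0$. Every nonempty closed invariant subset of a cone contains the vertex. A \emph{test configuration} of a cone is a $\C^*$-equivariant family of cones over $\A^1$ with that general fiber.

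\begin{proposition}\label{dict}
The map $X\mapsto\Spec R(X)$ identifies polarized Fano fibrations of Hilbert function $h$ with the cones for which the factor $\C^*\subset\T$ acts freely in codimension one on $C\setminus V(R_{m>0})$. This condition is open and closed in families. Special test configurations of $X$ correspond to test configurations of its cone with an invariant generator of $\Lambda$.
\end{proposition}

\begin{proof}
The variety $\Spec_X\bigoplus_{m\ge0}\OO(-mK_X)$ is klt, since it is locally a quasi-\'etale quotient of the product of an index one cover with $\A^1$. Over $X^{\rm reg}$ it is the total space of $K_X$, where the differential of the tautological $n$-form is a nowhere vanishing form $\Omega$ of weight $\chi_0$. The map to $\Spec R(X)$ is proper and birational, hence crepant. So $\Spec R(X)$ is a cone.

Conversely, put $X=\Proj R$ for the grading by $m$, and $Y=\Spec R_{m=0}$. Then $X$ is locally a quasi-\'etale quotient of a slice of $C$, so it is klt. Contracting $\Omega$ with the Euler field identifies $\OO_X(m)$ with $\OO(-mK_X)$ equivariantly. If $V(R_{m>0})$ is a divisor, the order of a homogeneous function along it is its degree $m$. So in all cases normality gives $R=R(X)$.

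In a family, a divisor of a fiber fixed by $\mu_q\subset\C^*$ lies generically in the smooth locus. There the fixed loci of $\mu_q$ and of $\C^*$ are smooth over the base. Thus the divisor deforms to nearby fibers, and it is fixed by $\C^*$ if and only if its deformations are. Such a divisor also specializes to a divisor, since it contains the vertex. Hence the condition is open and closed.

On a special test configuration the sheaves $\OO(-mK)$ are Cohen-Macaulay \cite[5.25]{KM}, and they have no higher cohomology by Kawamata-Viehweg vanishing. So the anticanonical ring commutes with restriction to fibers. The inverse construction is $\Proj$.
\end{proof}

\noindent{\bf Definition 2.1.}
The stack $\M(h,\xi)$ parametrizes families of cones whose geometric fibers come from K-semistable polarized Fano fibrations, together with a trivialization of $\Lambda$.
\medskip

A family can be \emph{twisted} by a cocharacter $\eta$ of $\T$ and a line bundle $\mathcal A$. This replaces $\RR_\chi$ by $\RR_\chi\otimes\mathcal A^{\eta(\chi)}$ and $\Lambda$ by $\Lambda\otimes\mathcal A^{\eta(\chi_0)}$. Taking $\eta=m$, we see that dropping the trivialization replaces $\M(h,\xi)$ by $\M(h,\xi)\times B\C^*$. This does not affect good moduli spaces. By Proposition~\ref{dict} we may therefore work with all cones, without trivializations, and restrict to an open and closed part at the end.

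\subsection{Weights and filtrations}
Let $\Aut(C)$ be the group of graded automorphisms of a cone $C$, and let $\T\subset\T'\subset\Aut(C)$ be a torus with character lattice $M'$. We still write $\chi_0\in M'$ for the weight of $\Omega$. Let $\sigma\subset M'_\R$ be the cone spanned by the weights of $R$. A \emph{Reeb vector} is a real cocharacter which is positive on $\sigma\setminus0$. For example, $\xi+tm$ is a Reeb vector for $t\gg0$. We fix a primitive integral Reeb vector $\zeta_0$ of $\T$, call $\zeta_0(\chi)$ the degree of $R_\chi$, and put $a=\zeta_0(\chi_0)$.

All \emph{filtrations} $F$ of $R$ will be decreasing, multiplicative and $\T'$-invariant. We require the order $F(f)$ of a nonzero homogeneous element to lie between $0$ and a constant times its degree. All \emph{valuations} $w$ will be $\T'$-invariant, divisorial and nonnegative on $R$. They define filtrations, and $A(w)$ denotes the log discrepancy. Let $j_F(\chi)$ be the sum of the jumping numbers of $F$ on $R_\chi$.

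The weight, together with a flag valuation of $\C(C)^{\T'}$, gives a valuation $\nu$ on homogeneous elements with values in $\Z^{n+1}$ and one-dimensional leaves. Let $\Sigma\subset\R^{n+1}$ be the closed cone spanned by its values. It projects linearly onto $\sigma$, and $\Delta=\Sigma\cap\{\zeta_0=1\}$ is an Okounkov body. The concave transform $\phi_F$ is the least upper semicontinuous concave function on $\Sigma$, homogeneous of degree one, with $\phi_F(\nu(f))\ge F(f)$.

By a \emph{weight} for $\T'$ we mean a continuous function $P$ on $\sigma\setminus0$ which is homogeneous of degree $-(n+2)$. A weight for $\T$ is also one for $\T'$. The equidistribution theorem for Okounkov bodies \cite{KK,BC} gives
\begin{equation}\label{S}
S_P(F):=\lim_{k\to\infty}k\sum_{\zeta_0(\chi)=k}P(\chi)j_F(\chi)=\int_\Delta P\phi_F .
\end{equation}
The integrand is homogeneous of degree $-(n+1)$. Hence the integral can equally be taken over any slice $\Sigma\cap\{\zeta=1\}$ with the measure $dy/d\zeta$, including the slice $\Pi=\Sigma\cap\{m=1\}$, which may be unbounded. For a cocharacter $\eta$ of $\T'$ we put $S_P(\eta)=\int_\Delta P\eta$. We call $P$ \emph{balanced} for $\T'$ if $S_P(\eta)=\eta(\chi_0)$ for all such $\eta$. This condition, and the norm $\|P\|=\int_\Delta|P|$, depend only on the Hilbert function for $\T'$. We set
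\[
\delta_P(C)=\inf_w\frac{A(w)}{S_P(w)}.
\]

The \emph{soliton weight} is
\[
g(\alpha,m)=\W(\xi)^{-1}m^{-(n+2)}e^{-\xi(\alpha)/m},
\]
extended by zero to $\{m=0\}$. It is continuous because $\xi$ is positive there. We abbreviate $S=S_g$ and $\delta=\delta_g$. Computing on $\Pi$, we find that the Futaki invariant of a test configuration is
\begin{equation}\label{fut}
\Fut=\eta(\chi_0)-S(\eta),
\end{equation}
evaluated on the central fiber. We use \eqref{fut} to define K-stability for all cones. Product configurations show that on a K-semistable cone $g$ is balanced for every $\T'$. \emph{We assume from now on that $g$ is balanced for $\T$}, since otherwise the moduli stack is empty. Then $\delta\le1$, and twisting does not change $\Fut$.

After a twist, the cocharacter $\eta$ of a test configuration is a Reeb vector of the central fiber. The filtration is then given by a valuation $w$, and the relative canonical module is generated by $t^{-A(w)}\Omega$. Thus
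\begin{equation}\label{val}
A(w)=\eta(\chi_0),\qquad S_P(w)=S_P(\eta).
\end{equation}

A \emph{basis divisor} of level $k$ for $P$ is a divisor
\[
D_k=k\sum_{\zeta_0(\chi)=k}P(\chi)\sum_i\dd(f_{\chi,i}),
\]
where $\{f_{\chi,i}\}_i$ is a basis of $R_\chi$.

\begin{lemma}\label{basic}
There is a constant $c=c(h,\xi)>0$ such that the following hold.
\begin{enumerate}
\item[(a)] $S(F)\ge c\max_\Delta\phi_F$. In particular, if $\|P-g\|\le c\theta$ then
\[
(1-\theta)S\le S_P\le(1+\theta)S.
\]
\item[(b)] Suppose $P\ge g/2$ and $\delta_P(C)\ge1$. For $0<t<1$ and $k\gg0$, the pair $(C,tD_k)$ is klt for every basis divisor $D_k$.
\item[(c)] If two valuations satisfy $w_i\ge F$ and $S(w_i)=S(F)$, then $w_1=w_2$.
\end{enumerate}
\end{lemma}

In the situation of (a) we say that $P$ is \emph{$\theta$-close} to $g$.

\begin{proof}
(a) By concavity, $\phi_F\ge\frac12\max\phi_F$ on a subset of $\Delta$ of relative volume $2^{-n}$. The function $g$ is positive almost everywhere on $\Delta$, and its distribution depends only on $h$ and $\xi$. So its integral over such a subset is bounded below.

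(b) We have $w(D_k)\le k^{-n}\sum_y(P\phi_w)(y/k)$, where $y$ runs over the values of $\nu$ in degree $k$. Concave functions $\Delta\to[0,1]$ are equicontinuous on compact subsets of the interior. As in \cite{BJ}, it follows that
\[
w(D_k)\le S_P(w)+o(1)\max\phi_w\le(1+o(1))A(w)
\]
uniformly in $w$. Since $D_k$ is invariant, it is enough to test invariant valuations.

(c) Put $F'=\min(w_1,w_2)$. Then $S(F')=S(w_1)$, so $\phi_{F'}=\phi_{w_1}$ almost everywhere. Take a basis $\{e_i\}$ in degree $k$ compatible with both valuations. Formula \eqref{S} for $P=\zeta_0^{-(n+2)}$ gives
\begin{equation}\label{small}
\sum_i\big(w_1(e_i)-w_2(e_i)\big)_+=o(k^{n+1}).
\end{equation}
Suppose $w_1(f)>w_2(f)$ for a homogeneous $f$. Consider the multiples of $f^j$ in degree $k$, with $j$ chosen so that the cofactor has degree $\theta k+O(1)$. On the nonzero elements of this subspace, $w_1\ge jw_1(f)$ and $w_2\le jw_2(f)+O(\theta k)$. For small fixed $\theta>0$ the two bounds differ by at least a positive multiple of $k$. The number of $e_i$ satisfying both bounds is at least the dimension of the subspace, which is of order $k^n$. This contradicts \eqref{small}. Hence $w_1\le w_2$, and equality follows by symmetry.
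\end{proof}

\subsection{Log Fano pairs and cones}
For a projective log Fano pair $(Z,B)$ with rational coefficients, let $\delta(Z,B)=\inf_EA_{Z,B}(E)/S_{Z,B}(E)$ be the usual stability threshold. The pair is K-semistable if and only if $\delta(Z,B)\ge1$. We shall use the following results; see also \cite{Xu}.

\begin{theorem}\label{known}
Let $\G$ be a connected reductive group acting on a log Fano pair $(Z,B)$.
\begin{enumerate}
\item \cite{BL} The threshold of the geometric fibers is lower semicontinuous in $\Q$-Gorenstein families of log Fano pairs over a normal base.
\item \cite{LXZ,BLZ,BHLX,Zhu} If $\delta(Z,B)<1$, it is computed by a $\G$-invariant divisor. This divisor induces a $\G$-equivariant special test configuration whose central fiber has the same threshold.
\item \cite{Zhu,LWX} Suppose $(Z,B)$ is K-semistable. If every K-semistable central fiber of a $\G$-equivariant special test configuration is isomorphic to $(Z,B)$, then $(Z,B)$ is K-polystable.
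\item \cite{LXZ,XZ20} K-semistable pairs with fixed dimension, volume and coefficients form a finite type quotient stack by a projective linear group. It has a projective good moduli space $\MM^{\rm KE}$, whose points are the K-polystable pairs and on which the CM line bundle $\lambda_{\rm KE}$ is ample.
\end{enumerate}
\end{theorem}

\begin{theorem}{\bf (Xu-Zhuang \cite[Theorem 1.4]{XZ24})}\label{bdd}
Consider Fano cone singularities of a fixed dimension, each with a Reeb vector. Suppose the local volumes at the vertices have a positive lower bound, and the normalized volumes of the Reeb vectors have an upper bound. Then they are fibers of finitely many families of finite type with fiberwise good torus actions, each Reeb vector being a real cocharacter of the corresponding torus.
\end{theorem}

\section{The Reduction to Log Fano Pairs}\label{red}

\noindent{\bf Definition 3.1.}
A weight for $\T'$ is \emph{algebraic} if it has the form
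\[
p=\frac{\ell_1\cdots\ell_N}{\zeta^{N+n+2}},
\]
where $\ell_1,\dots,\ell_N,\zeta$ are rational Reeb vectors and $S_p(\zeta)=\zeta(\chi_0)$.

\begin{lemma}\label{approx}
If $g$ is balanced for $\T'$, then for every $\theta>0$ there is a balanced algebraic weight for $\T'$ which is $\theta$-close to $g$.
\end{lemma}

\begin{proof}
Let $\eta$ vary near $\xi$ in the hyperplane $\{\eta(\chi_0)=0\}$. On $\Pi$ we have $\eta\ge c'\zeta_0-c''$ for some constants $c',c''>0$. By dominated convergence, the functions
\[
\eta\mapsto\int_\Pi(1+\eta/N)^{-(N+n+1)}
\]
converge uniformly near $\xi$ to $\int_\Pi e^{-\eta}$. The limit is strictly convex, and $\xi$ is its critical point because $g$ is balanced. So these functions have critical points $\eta_N\to\xi$. For large $N$ the vector $\zeta_N=m+\eta_N/N$ is a Reeb vector, and criticality says that a positive multiple
\[
g_N=c_N\,m^N\zeta_N^{-(N+n+2)}
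\]
is balanced. Dominated convergence also gives $\|g_N-g\|=\int_\Pi|g_N-g|\zeta_0\to0$.

Fix a large $N$, and let $m'$ and $\zeta$ be rational Reeb vectors close to $m$ and $\zeta_N$. The bilinear form
\[
b(\ell,\eta)=\int_{\Sigma\cap\{\zeta=1\}}(m')^N\ell\,\eta
\]
is positive definite. It is rational, since its values on lattice vectors are leading coefficients of rational quasi-polynomials. Let $\ell$ be the rational vector with $b(\ell,\eta)=\eta(\chi_0)$ for all $\eta$. As $(m',\zeta)\to(m,\zeta_N)$ we have $\ell\to c_N\zeta_N$, so $\ell$ is a Reeb vector. The weights $\ell\,(m')^N\zeta^{-(N+n+3)}$ are algebraic and balanced, and they converge to $g_N$ uniformly on $\Delta$.
\end{proof}

We now realize an algebraic weight $p$ geometrically, allowing a small boundary. A \emph{divisor of weight $\chi_0$} is a divisor $D=\frac1r\dd(f)$ with $0\ne f\in R_{r\chi_0}$, the weight being taken in $M'$. Let $\eps\in[0,1)$ be rational with $(C,\eps D)$ klt, and set
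\[
\delta_p(C,\eps D)=\inf_w\frac{A(w)-\eps w(D)}{(1-\eps)S_p(w)}.
\]
Let $\ell_i'$ be the multiple of $\ell_i$ with $(1-\eps)\ell'_i(\chi_0)=2$. Choose a sublattice $M_1\subset M'$ of finite index on which $\zeta$ and all $\ell'_i$ are integral. Using the grading by $\zeta$, define
\begin{equation}\label{Z}
V=\Proj\bigoplus_{\chi\in M_1}R_\chi,\qquad
Z=\Proj\bigoplus_{\chi\in M_1}R_\chi\otimes H^0\big((\PP^1)^N,\OO(\ell'_1(\chi),\dots,\ell'_N(\chi))\big).
\end{equation}
The variety $V$ is the quotient of the punctured cone by a one-dimensional subgroup of $\T'$. Let $B$ be the boundary on $V$ induced by $\eps D$ and the ramification. Then $(V,B)$ is klt and $-(K_V+B)\sim_\Q\OO(a')$, where $a'=(1-\eps)\zeta(\chi_0)$.

Since the $\ell_i'$ are Reeb vectors, the line bundles in \eqref{Z} are ample for $\chi\ne0$. Hence $Z$ is the bundle with fiber $V$ over $(\PP^1)^N$ associated with $\ell_1',\dots,\ell_N'$. Let $B_Z$ be the boundary induced by $B$. The log canonical form has weight $(1-\eps)\chi_0$, so the relative log anticanonical class of the bundle is $\OO_Z(a')\otimes\OO(-2,\dots,-2)$. Therefore
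\[
-(K_Z+B_Z)\sim_\Q\OO_Z(a').
\]
Thus $(Z,B_Z)$ is a log Fano pair with an action of $\G=\T'\times{\rm SL}_2^N$. We denote it by $Z_p(C,\eps D)$, or by $Z_p(C)$ if $\eps=0$. The construction takes families over a normal base to $\Q$-Gorenstein families. The ramification divisors commute with restriction to fibers by the argument in Proposition~\ref{dict}.

\begin{proposition}\label{real}
\begin{enumerate}
\item[(a)] $\delta_p(C,\eps D)=\min\{1,\delta(Z_p(C,\eps D))\}$.
\item[(b)] Consider a $\T'$-equivariant family of klt pairs $(C,\eps D)$ over a punctured smooth curve. Suppose the associated pairs $Z_p$ extend over the puncture to a $\G$-equivariant family of log Fano pairs. After a finite base change, this extension is obtained by applying $Z_p$ to an extension of the given family. The same holds for test configurations.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) A Borel subgroup of ${\rm SL}_2^N$ acts on its fixed fiber $V$ through $\T'$. So $\G$-invariant divisorial valuations on $Z$ correspond to $\T'$-invariant ones $v$ on $V$, with the same log discrepancy. The invariant valuations on $C$ are given on $R_\chi$ by $w(f)=v(f)+t\zeta(\chi)$, with $t\ge0$ and $v$ possibly trivial. We have
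\[
A(w)-\eps w(D)=A_{V,B}(v)+ta'.
\]
The space $R_\chi$ occurs in \eqref{Z} with multiplicity $\prod_i(\ell_i'(\chi)+1)$. So \eqref{S} on the slice $\{\zeta=1\}$, together with $S_p(\zeta)=\zeta(\chi_0)$, gives
\[
(1-\eps)S_p(w)=S_{Z,B_Z}(v)+ta'.
\]
Now apply Theorem~\ref{known}(2).

(b) Let $O$ be the local ring at the puncture, $K$ its fraction field, and $R_K$ the ring of the generic cone. The section ring of a divisible multiple of the log anticanonical class of the extension is a $\G$-stable $O$-lattice in a Veronese subring of the second ring in \eqref{Z}. By complete reducibility it has the same form, with $M_1$ replaced by a sublattice $M_2$ of finite index and $R_\chi$ replaced by lattices $\RR'_\chi\subset(R_K)_\chi$. The sum $\RR'=\bigoplus_{\chi\in M_2}\RR'_\chi$ is the image of the section ring under evaluation at a point of $(\A^2\setminus0)^N$, so it is a finitely generated algebra.

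The extension is therefore a bundle over $(\PP^1)^N$ with fiber $\Proj\RR'$, and $\Proj\RR'$ is itself a family of log Fano pairs. Its cone $\Spec\RR'$, with the induced boundary plus the special fiber, is plt. Let $\RR$ be the integral closure of $\RR'$ in $R_K$. After adjoining a root of the uniformizer, Abhyankar's lemma shows that $\Spec\RR\to\Spec\RR'$ is unramified over the generic point of the special fiber. So the special fiber $C_0$ of $\Spec\RR$ is reduced, and $(\Spec\RR,\eps D+C_0)$ is plt by \cite[5.20]{KM}.

The grading shows that $C_0$ is connected. Hence it is normal and irreducible, and $(C_0,\eps D_0)$ is klt. After multiplication by a power of the uniformizer, $\Omega$ generates the canonical module of $\RR$. Each $\RR_\chi$ is free of the correct rank, so $C_0$ is a cone. By adjunction, $Z_p(C_0,\eps D_0)$ is the given special fiber. All these steps are compatible with a $\C^*$-action on the base.
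\end{proof}

\begin{corollary}\label{crit}
\begin{enumerate}
\item[(a)] The number $\delta(C)$ does not depend on $\T'$, and it is lower semicontinuous in families.
\item[(b)] Suppose $\delta(C)<1$ and $\theta>0$. There is a $\T'$-equivariant test configuration, with $\eta$ a Reeb vector of the central fiber $C_0$, such that
\[
\eta(\chi_0)/S(\eta)<\delta(C)+\theta\qquad\text{and}\qquad\delta(C_0)>\delta(C)-\theta.
\]
\item[(c)] A cone is K-semistable if and only if $\delta(C)=1$. In this case, a test configuration has $\Fut=0$ if and only if its central fiber is K-semistable.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemmas~\ref{basic}(a) and \ref{approx}, $\delta$ is a uniform limit of functions $\delta_p$, with $p$ algebraic for $\T$. We may use the same pair $Z_p(C)$ for $\T$ and $\T'$. So (a) follows from Proposition~\ref{real}(a) and Theorem~\ref{known}(1), applied on the normalization of the base.

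For (b), take $p$ close enough to $g$ that $\delta_p(C)<1$. Theorem~\ref{known}(2) and Proposition~\ref{real} give a test configuration whose valuation computes $\delta_p(C)$, with $\delta_p(C_0)=\delta_p(C)$. Adding a small rational multiple of $\zeta$ and rescaling makes $\eta$ a Reeb vector. Now let $p\to g$.

The first claim in (c) follows from (b), \eqref{fut} and \eqref{val}. If $C_0$ is K-semistable, then $g$ is balanced for every torus of $C_0$, so $\Fut=0$. Conversely, suppose $\Fut=0$ and $C_0$ is not K-semistable. By (b), $C_0$ has a destabilizing test configuration commuting with $\eta$; call its cocharacter $\eta'$. Embed both configurations by sufficiently many weight spaces. For $j\gg0$, the one-parameter subgroup $j\eta+\eta'$ degenerates $C$ to the second central fiber. Its Futaki invariant is negative by the linearity of \eqref{fut}, a contradiction.
\end{proof}

\section{The Moduli Space}\label{mod}

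\subsection{Boundedness and openness}\label{open}
Suppose $\delta(C)\ge\frac14$. By Lemma~\ref{basic}(a), every nonzero homogeneous $f$ of degree $k$ satisfies $w(f)\le4c^{-1}A(w)k$. For $w$ centered at the vertex it follows that
\[
A(w)^{n+1}{\rm vol}(w)\ge(c/4)^{n+1}{\rm vol}(\zeta_0),
\]
and ${\rm vol}(\zeta_0)$ is determined by $h$. The local volume is the infimum of the left side over invariant divisorial valuations \cite[\S4]{LX}. So Theorem~\ref{bdd} applies to $(C,\zeta_0)$.

Stratify the resulting families so that the moment cone and the canonical weight are constant. The log discrepancy is linear and is positive on the closed Reeb cone minus the origin, so Reeb vectors of log discrepancy $a$ form a bounded set. Hence there is a finite set $\Xi\subset M\setminus0$ such that every cone with $\delta\ge\frac14$ is generated by the $R_\chi$ with $\chi\in\Xi$.

Let $H$ parametrize the cones generated in these weights, together with bases of $R_\chi$ for $\chi\in\Xi$. Having rational Gorenstein singularities is an open condition \cite{El}. So $H$ is an open subscheme of a projective multigraded Hilbert scheme \cite{HS}. The group ${\rm GL}_\Xi=\prod_{\chi\in\Xi}{\rm GL}_{h(\chi)}$ acts on $H$, linearly in a projective embedding.

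Fix a maximal torus of ${\rm GL}_\Xi$. Its real cocharacters can be divided into finitely many relatively open rational cones $\tau$ with the following properties. The signs of the weights of $\eta\in\tau$ on the generators depend only on $\tau$. The limit of any given point of $H$ under $\eta$ also depends only on $\tau$, and it is fixed by the subtorus spanned by $\tau$. We call $(\tau,H_i)$ a \emph{type} if $H_i$ is a connected component of the fixed locus of this subtorus in $H$. There are finitely many types. The refined Hilbert function and the weight of $\Omega$ are constant along $H_i$. Hence the linear functions $\eta(\chi_0)$ and $S_P(\eta)$ of $\eta\in\tau$ depend only on the type.

\begin{proposition}\label{gap}
There is $\gamma\in(0,\frac12)$ such that every cone with $\delta(C)>1-\gamma$ is K-semistable. The K-semistable locus $H^{ss}\subset H$ is open, and the stack of K-semistable cones is $[H^{ss}/{\rm GL}_\Xi]$.
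\end{proposition}

\begin{proof}
Consider the types for which $\tau$ is positive on the generators, and put
\[
\delta(\tau,H_i)=\inf_{\eta\in\tau}\eta(\chi_0)/S(\eta).
\]
Let $\frac12\le\delta(C)<1$. Say that a type occurs if some point in the orbit of $C$ has its limit along $\tau$ in $H_i$. Then every integral $\eta\in\tau$ defines a test configuration of $C$, so $\delta(C)\le\delta(\tau,H_i)$ by \eqref{val}.

For $\theta<\frac14$, the central fiber in Corollary~\ref{crit}(b) is generated in the weights $\Xi$. So some occurring type has $\delta(\tau,H_i)<\delta(C)+\theta$. It follows that $\delta(C)$ is one of the finitely many numbers $\delta(\tau,H_i)$. This gives $\gamma$. Openness now follows from Corollary~\ref{crit}(a).
\end{proof}

\subsection{Separatedness}
Let $O$ be a discrete valuation ring essentially of finite type over $\C$, with uniformizer $\varpi$, fraction field $K$ and residue field $\kappa$. Consider the surfaces
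\[
\mathcal S=\Spec O[t]\qquad\text{and}\qquad\mathcal S=\Spec O[s,t]/(st-\varpi),
\]
where $\C^*$ acts on $t$ and $s$ with weights $-1$ and $1$. Put $x=\varpi$ in the first case and $x=s$ in the second, and let $0$ be the point $x=t=0$. By \cite[Theorem A and \S5]{AHH}, a finite type stack over $\C$ with affine diagonal has a separated good moduli space if, in both cases, equivariant families over $\mathcal S\setminus0$ extend uniquely over $\mathcal S$. These are the conditions of $\Theta$-reductivity and S-completeness.

\begin{theorem}\label{sep}
The stack $[H^{ss}/{\rm GL}_\Xi]$ has a separated good moduli space $\MM$ of finite type. Its closed points correspond to the K-polystable cones.
\end{theorem}

\begin{proof}
A family over $\mathcal S\setminus0$ includes a K-semistable family $C_O=\Spec R$ over $O$. In the first case the remaining datum is a test configuration of $C_K$ with K-semistable central fiber. In the second case it is another K-semistable family $R'$ over $O$ with $R'_K=R_K$. Twist by a large multiple of $\zeta_0$. Let $w$ be the valuation of the test configuration in the first case, and the $\varpi$-adic valuation of $R'$ in the second. It is then positive on $R$ in positive degrees.

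The only possible extension is the direct image
\[
\RR=\bigoplus_{j\in\Z}\{f\in R: w(f)\ge j\}\,t^{-j}.
\]
Each $R_\chi$ has an $O$-basis $\{e_i\}$ such that the elements $e_it^{-w(e_i)}$ form a basis of $\RR_\chi$. To obtain it, split the filtration in the first case and use elementary divisors in the second. The quotient $\RR/x\RR$ is the Rees algebra of a filtration $F$ of $R_\kappa$ with jumping numbers $w(e_i)$. Let $D_k$ be the divisor on $C_O$ formed from these bases and the weight $g$. Then $w(D_k)\to S(F)$. Let $A$ be the log discrepancy of $w$ with respect to $(C_O,C_\kappa)$.

\emph{Step 1: $A=S(F)$, and $\RR$ is finitely generated.}
Let $0<b<1$. By Lemma~\ref{basic}(b) and inversion of adjunction, $(C_O,C_\kappa+bD_k)$ is log canonical for $k\gg0$. Hence $A\ge S(F)$. In the first case $A-S(F)$ is the Futaki invariant of the given test configuration, which is zero. In the second case $\Omega=\varpi^A\Omega'$ up to a unit. So $A-S(F)$ is unchanged by twisting and changes sign when $R$ and $R'$ are exchanged, and again it is zero.

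Thus the log discrepancy $A-b\,w(D_k)$ can be made arbitrarily small. As $C_O$ is klt, \cite[Corollary 1.4.3]{BCHM} extracts the divisor of $w$, and its Rees algebra $\RR$ is finitely generated.

\emph{Step 2: the extension is log canonical.}
The scheme $\CC=\Spec\RR$ is normal and flat over $\mathcal S$. Its relative canonical module is generated by $t^{-A}\Omega$, since this holds in codimension one. Pull back the log canonical pair
\[
\big(C_O\times\A^1,\ (C_\kappa+bD_k)\times\A^1+\dd t\big)
\]
by the birational morphism $\CC\to C_O\times\A^1$. The resulting boundary is at least $\dd x+(1-A+b\,w(D_k))\dd t$. In the limit we find that $(\CC,\dd x+\dd t)$ is log canonical.

In particular $\CC$ is klt, hence Cohen-Macaulay, and the pair has simple normal crossings at the generic points of $\{x=t=0\}$. So $\CC'=\{x=0\}$ is normal, and $(\CC',\dd t)$ is log canonical by adjunction.

\emph{Step 3: the central fiber is a K-semistable cone.}
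We extend scalars to $\bar\kappa$. Let $u$ be an invariant divisorial log canonical place of $(\CC',\dd t)$, scaled so that $u(t)=1$. It is determined by its restriction $w_u$ to $R_\kappa$. Since $u\ge0$ on the Rees algebra, $w_u\ge F$. Since $t^{-A}\Omega$ generates the canonical module, $A(w_u)=A$. Therefore
\[
S(F)\le S(w_u)\le A(w_u)=S(F).
\]
By Lemma~\ref{basic}(c) there is only one such $u$. On an equivariant log resolution we see that $(\CC',\dd t)$ is plt with irreducible boundary. So the central fiber is a cone. As $\Fut(\CC')=A-S(F)=0$, it is K-semistable by Corollary~\ref{crit}(c). This proves the existence of $\MM$.

The map $H^{ss}\to\MM$ is an affine good quotient. By the Hilbert-Mumford criterion, an orbit is closed if and only if all its test configurations with K-semistable central fiber are products. By Corollary~\ref{crit}(c), this is K-polystability.
\end{proof}

\subsection{Properness}
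We now show that a K-polystable cone remains stable when the weight is perturbed, by an amount which does not depend on the cone.

\begin{proposition}\label{unif}
There is a rational $\eps\in(0,\gamma)$, depending only on $h$ and $\xi$, with the following property. Let $C$ be K-polystable and let $\T'$ be a maximal torus of $\Aut(C)$.
\begin{enumerate}
\item[(a)] If $p$ is a balanced algebraic weight for $\T'$ which is $\eps$-close to $g$, then $Z_p(C)$ is K-polystable.
\item[(b)] If $P$ is a balanced weight for $\T'$ with $P\ge(1-\eps)g$, then $\delta_P(C)=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose a $\T'$-equivariant test configuration has K-semistable central fiber $C_0$. Then $C_0\cong C$, so $\T'$ is a maximal torus of $\Aut(C_0)$. Hence $\eta$ is a cocharacter of $\T'$, and the configuration is the corresponding product.

Let $p$ be as in (a), let $D$ be a divisor of weight $\chi_0$, and let $\eps'\in\{0,\eps\}$. We claim that
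\begin{equation}\label{claim}
\delta_p(C,\eps'D)=1 .
\end{equation}
Lemma~\ref{basic}(a) gives $w(D)\le a\max\phi_w\le c_1A(w)$, where $c_1=a/c$. Choose $\eps$ so small that
\[
(1-\eps)^2\,\frac{1-c_1\eps}{1+\eps}>1-\gamma .
\]
Then $(C,\eps'D)$ is klt and $\delta_p(C,\eps'D)\ge(1-c_1\eps)/(1+\eps)$.

Suppose \eqref{claim} fails. By Theorem~\ref{known}(2) and Proposition~\ref{real}, a valuation $w$ computing $\delta_p(C,\eps'D)$ induces a test configuration whose central fiber $(C_0,\eps'D_0)$ has the same threshold. Then
\[
\delta(C_0)\ge(1-\eps)^2\delta_p(C_0,\eps'D_0)>1-\gamma.
\]
So $C_0$ is K-semistable by Proposition~\ref{gap}, and $w$ is given by a cocharacter $\eta$ of $\T'$. Since $p$ is balanced, $A(w)=w(D)=S_p(w)=\eta(\chi_0)$. The ratio defining $\delta_p(C,\eps'D)$ is therefore $1$ at $w$, a contradiction. This proves \eqref{claim}.

In particular $Z_p(C)$ is K-semistable. By Proposition~\ref{real}, any K-semistable $\G$-equivariant special degeneration of it comes from a degeneration $C_0$ of $C$ with $\delta_p(C_0)=1$. Then $\delta(C_0)\ge1-\eps$, so $C_0$ is K-semistable and the degeneration is a product. Theorem~\ref{known}(3) gives (a).

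For (b), let $p\to g$ in \eqref{claim}, using Lemma~\ref{approx}. We obtain
\begin{equation}\label{ineq}
A(w)\ge(1-\eps)S(w)+\eps\sup_Dw(D).
\end{equation}
Write $P=(1-\eps)g+\eps Q$, so that $Q$ is nonnegative and balanced. The point $y_Q=\int_\Delta Q(y)\,y$ lies in the interior of $\Sigma$ and projects to $\chi_0$. Jensen's inequality gives $S_Q(w)\le\phi_w(y_Q)$. At a rational interior point $y$, the value $\phi_w(y)$ is the supremum of $w(f)/r$ over all $f$ and $r$ with $\nu(f)=ry$. Approximating $y_Q$ by rational points over $\chi_0$, we get $S_Q(w)\le\sup_Dw(D)$. So \eqref{ineq} gives $A(w)\ge S_P(w)$.
\end{proof}

\begin{proposition}\label{fill}
Let $W\subset\MM$ be an irreducible closed subspace. There is a family of K-polystable cones over a smooth variety $U$, inducing a quasi-finite dominant map $U\to W$, and a torus $\T'$ acting as a maximal torus on every fiber. Let $p$ be a weight as in Proposition~\ref{unif}(a). Then:
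\begin{enumerate}
\item[(a)] The map $U\to\MM^{\rm KE}$ given by $u\mapsto Z_p(C_u)$ has finite fibers.
\item[(b)] For any smooth curve mapping to $U$, the family extends $\T'$-equivariantly over the smooth completion of a finite cover of the curve, in such a way that all fibers $C$ and all pairs $Z_p(C)$ are K-semistable.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the closed orbit over the geometric generic point of $W$, choose a maximal torus of its stabilizer, and spread out. Closedness of orbits and the rank of stabilizers are constructible, so we obtain $U$ after shrinking.

(a) The pairs $Z_p(C_u)$ are K-polystable, so they are isomorphic along a fiber of the map. A log Fano pair has at most countably many $\G$-actions up to conjugacy, since $\G$ is reductive. The action determines a ring $\bigoplus_{\chi\in M_2}R_\chi$ as in the proof of Proposition~\ref{real}, with its boundary. The cone $C_u$ is a cover of fixed degree of the spectrum of this ring, \'etale away from the boundary and the singular locus. There are finitely many such covers. So the fibers of the map are countable, hence finite.

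(b) We first extend $Z_p$ equivariantly over a puncture. The map to $\MM^{\rm KE}$ extends by properness. Over an affine neighborhood of the limit point, the K-moduli stack is $[H'/{\rm PGL}]$ with $H'$ affine. Choose a basis of sections in which the representation of $\G$ is constant. Then the generic fiber is a point of the fixed locus $(H')^\G$.

Let $\G^c$ be the centralizer of the image of $\G$ in ${\rm PGL}$. By Luna's theorem \cite{Lu75}, the map $(H')^\G/\!/\G^c\to H'/\!/{\rm PGL}$ is finite. So the image of our point in $(H')^\G/\!/\G^c$ extends over the puncture. By semistable reduction for affine quotients, the point itself extends in $(H')^\G$ after a finite base change and a translation by $\G^c$. This gives a K-semistable $\G$-equivariant extension.

By Proposition~\ref{real} it comes from a cone $C_0$ with $\delta_p(C_0)=1$. Then $\delta(C_0)\ge1-\eps$, so $C_0$ is K-semistable. A single finite cover serves for the finitely many punctures.
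\end{proof}

\begin{corollary}\label{proper}
The space $\MM$ is proper.
\end{corollary}

\begin{proof}
It is separated and of finite type. By Proposition~\ref{fill}(b), every closed irreducible curve in it is the image of a projective curve. Properness follows from Chow's lemma.
\end{proof}

\section{The CM Class}\label{proj}

\subsection{Semipositivity}
For a $\T'$-equivariant family of cones over a smooth projective curve $\Gamma$, and a weight $P$, set
\begin{equation}\label{dP}
d_P=\frac{S_P(\zeta_0)}a\deg\Lambda-\lim_{k\to\infty}k\sum_{\zeta_0(\chi)=k}P(\chi)\deg\RR_\chi .
\end{equation}
This is unchanged by twisting with $\zeta_0$, so we may assume that all slopes of the $\RR_\chi$ are nonnegative. The Harder-Narasimhan filtrations then induce a filtration $F_{\rm HN}$ on any fiber, as in \cite{XZ20}, and the limit in \eqref{dP} equals $S_P(F_{\rm HN})$. So $d_P$ is well-defined, linear in $P$ and continuous for $\|\cdot\|$. If $P$ is balanced, then
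\[
d_P=\deg\Lambda-S_P(F_{\rm HN}).
\]

When $\Lambda$ is trivial, computing on $\Pi$ shows that $d_g$ is the CM degree \eqref{cm}. For a balanced algebraic weight $p$, the relative log anticanonical class of the family of pairs $Z_p$ is $\OO(\zeta(\chi_0))\otimes\Lambda^{-1}$. By \eqref{Z} and Riemann-Roch,
\begin{equation}\label{ke}
d_p=c_p\deg\lambda_{\rm KE},
\end{equation}
where $c_p>0$ does not depend on the family.

\begin{lemma}\label{nef}
Suppose $P\ge g/2$ is balanced for $\T'$ and $\delta_P(C_z)=1$ for some $z\in\Gamma$. Then $d_P\ge0$.
\end{lemma}

\begin{proof}
Let $\mathcal V=\Proj_\Gamma\RR$ for the grading by $\zeta_0$. Let $\mathcal B$ be its ramification boundary, $L=\OO(1)$, and $\Phi$ the class of a fiber. Then $K_{\mathcal V/\Gamma}+\mathcal B\sim_\Q\Lambda-aL$.

Choose bases of the $\RR_\chi|_z$ compatible with $F_{\rm HN}$, and a point $z'\ne z$. Let $e$ be twice the genus of $\Gamma$. A bundle with all slopes at least $e$ is globally generated. So a basis element of order $\mu$ extends to a section of $\RR_\chi\big((e-\lfloor\mu\rfloor)z'\big)$. The basis divisor of level $k$ therefore extends to an effective divisor on $\mathcal V$,
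\[
\mathcal D_k\equiv a_kL-s_k\Phi,\qquad a_k\to a,\quad s_k\to S_P(F_{\rm HN}).
\]
We decrease its coefficients slightly to make them rational, keeping these limits.

Fix a rational $t\in(0,1)$ and an integer $b$ with $L+b\Phi$ ample. For $k\gg0$, Lemma~\ref{basic}(b) shows that $(\mathcal V,\mathcal B+t\mathcal D_k)$ has a klt fiber over $z$. This persists after adding a general effective $\Q$-divisor $\mathcal E\sim_\Q(a-ta_k)(L+b\Phi)$. Now $K_{\mathcal V/\Gamma}+\mathcal B+t\mathcal D_k+\mathcal E$ is $\Q$-linearly equivalent to the pullback of a divisor of degree
\[
\deg\Lambda-ts_k+b(a-ta_k).
\]
By the canonical bundle formula \cite{Am}, this divisor is the sum of an effective discriminant and a nef moduli part. So its degree is nonnegative. Let $k\to\infty$ and then $t\to1$.
\end{proof}

\subsection{Projectivity}
We can now prove our main result.

\begin{theorem}\label{main}
For any $h$ and $\xi$, the stack $\M(h,\xi)$ of K-semistable polarized Fano fibrations is an Artin stack of finite type. It has a projective good moduli space $\MM(h,\xi)$, whose closed points are the $T$-equivariant isomorphism classes of K-polystable fibrations. Furthermore, there is a unique class $\lambda\in N^1(\MM(h,\xi))_\R$ whose degree on every family over a smooth projective curve is the CM degree \eqref{cm}, and $\lambda$ is ample.
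\end{theorem}

\begin{proof}
By Proposition~\ref{dict}, Proposition~\ref{gap}, Theorem~\ref{sep} and Corollary~\ref{proper}, it remains to show that $\MM$ is projective and that $d_g$ defines an ample class on it. We may assume $\MM\neq\emptyset$.

\emph{Step 1: line bundles on $\MM$.}
Call a weight for $\T$ \emph{polynomial} if it restricts to a rational polynomial on $\{\zeta_0=1\}$. The polynomial weights have a $\Q$-basis consisting of products $P=\ell_1\cdots\ell_N\zeta_0^{-(N+n+2)}$ with integral Reeb vectors $\ell_i$. For such a product, formula \eqref{Z} with $\ell_i$ in place of $\ell'_i$ defines a flat projective family over any base. By the Knudsen-Mumford expansion \cite{KnM}, the line bundle
\[
\bigotimes_{\zeta_0(\chi)=k}\det\big(\RR_\chi\otimes\Lambda^{-k/a}\big)^{\prod_i(\ell_i(\chi)+1)}
\]
is, functorially, a polynomial in $k$ of degree at most $N+n+1$ for divisible $k$. Let $\lambda_P$ be minus the coefficient of $k^{N+n+1}$. By linearity, every polynomial weight $P$ gives a $\Q$-line bundle $\lambda_P$ on the stack. It has degree $d_P$ on curves. A cocharacter $\eta$ of $\Aut(C)$ acts on its fiber with weight $\pm\big(a^{-1}S_P(\zeta_0)\eta(\chi_0)-S_P(\eta)\big)$.

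Let $\NN$ be the affine space of weights for $\T$ which are balanced for every torus of every K-semistable cone. It contains $g$. Since there are finitely many types, $\NN$ is cut out by finitely many equations $S_P(\eta)=\eta(\chi_0)$. These are continuous for $\|\cdot\|$, and they have rational coefficients on polynomial weights. By the Weierstrass theorem and finite-dimensional linear algebra, the polynomial weights in $\NN$ are uniformly dense in $\NN$.

For a polynomial $P\in\NN$, the identity components of the stabilizers of closed points are reductive and act trivially on $\lambda_P$. The component groups have bounded order. So $\lambda_P$ descends to a $\Q$-line bundle on $\MM$ by \cite[Theorem 10.3]{Al}.

\emph{Step 2: the choice of a weight.}
Call a weight \emph{interior} if it vanishes near $\{m=0\}$. Interior weights are dense for $\|\cdot\|$. So, given a weight and finitely many linear functionals continuous for this norm, there is an interior weight on which they take the same values. Apply this to $P_0=\zeta_0^{-(n+2)}$ and the functionals defining $\NN$, and call the result $\psi$. For small $\theta>0$, the weight $g+\theta(P_0-\psi)$ lies in $\NN$ and is everywhere strictly larger than $(1-\eps)g$. By Step 1 there is a polynomial $P\in\NN$ with
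\begin{equation}\label{strict}
P>(1-\eps)g\quad\text{on }\sigma\setminus0 .
\end{equation}

\emph{Step 3: $\lambda_P$ is ample.}
Let $W\subset\MM$ be an irreducible closed subspace of positive dimension. Take $U$, $\T'$ and $p$ as in Proposition~\ref{fill}. Choose a smooth projective compactification $\overline U$ on which the two maps extend to morphisms $q_1:\overline U\to W$ and $q_2:\overline U\to\MM^{\rm KE}$. Both are generically finite onto their images. By \eqref{strict}, for small $\theta>0$ we can write
\[
P=\theta p+(1-\theta)P',\qquad P'\ge(1-\eps)g,
\]
where $P'$ is balanced for $\T'$. By Proposition~\ref{unif}(b), $\delta_{P'}(C_u)=1$ for all $u\in U$.

Take any irreducible curve in $\overline U$ which meets $U$. Let $\Gamma$ be the cover, with its family, given by Proposition~\ref{fill}(b). By separatedness, this family induces the maps $q_1$ and $q_2$ on $\Gamma$. Lemma~\ref{nef} and \eqref{ke} give
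\[
q_1^*\lambda_P\cdot\Gamma=\theta d_p+(1-\theta)d_{P'}\ge\theta c_p\,q_2^*\lambda_{\rm KE}\cdot\Gamma .
\]
By \cite{BDPP}, the class $q_1^*\lambda_P-\theta c_p\,q_2^*\lambda_{\rm KE}$ is pseudoeffective. Since $q_2^*\lambda_{\rm KE}$ is big, so is $q_1^*\lambda_P$.

The case $\dim W=1$ shows that $\lambda_P$ is nef. Hence $\lambda_P^{\dim W}\cdot W>0$ for all $W$. By the Nakai-Moishezon criterion for proper algebraic spaces \cite[Theorem 3.11]{Ko}, $\lambda_P$ is ample and $\MM$ is projective.

\emph{Step 4: the CM class is ample.}
Every curve in $\MM$ is dominated by the base of a family as in Proposition~\ref{fill}(b), and finitely many such curves span the dual of $N^1(\MM)_\R$. So the numerical classes $\lambda_Q$ of polynomial weights $Q\in\NN$ extend to an affine map $\NN\to N^1(\MM)_\R$, continuous for $\|\cdot\|$. The class $\lambda_Q$ is characterized by having degree $d_Q$ on every family over a curve. We put $\lambda=\lambda_g$. By Proposition~\ref{unif}(b) and Lemma~\ref{nef}, $\lambda_Q$ is nef whenever $Q\ge(1-\eps)g$.

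As in Step 2, there is an interior weight $\psi'\in\NN$ with $\lambda_{\psi'}=\lambda_P$ in $N^1(\MM)_\R$. For small $\theta>0$, the weight $Q=(g-\theta\psi')/(1-\theta)$ lies in $\NN$ and satisfies $Q\ge(1-\eps)g$. Thus
\[
\lambda=\theta\lambda_P+(1-\theta)\lambda_Q
\]
is the sum of an ample class and a nef class, so it is ample.
\end{proof}

Finally, we describe the moduli space near a smooth member. For compact solitons, compare \cite{In,CSZ,Fu}.

\begin{corollary}\label{local}
The K-polystable fibrations with $X$ smooth form an open subscheme of $\MM(h,\xi)$ which is normal and quasi-projective. For such $X$, the group $\Aut^T(X)$ of $T$-equivariant automorphisms is reductive, and near $[X]$ the moduli space is \'etale locally isomorphic to
\[
H^1(X,T_X)^T/\!/\Aut^T(X)
\]
near the origin. All small deformations of $X$ in $\M(h,\xi)$ are K-polystable if and only if the identity component of $\Aut^T(X)$ acts trivially on $H^1(X,T_X)^T$.
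\end{corollary}

\begin{proof}
In a family, the locus of singular points of the fibers is closed and $T$-invariant. So is its image in the family of bases $Y$, and this image contains the vertex of every fiber that it meets. Thus the singular fibrations form a closed substack, whose image in the good moduli space is closed. Stabilizers of closed points are reductive.

Let $X$ be smooth. Since $H^1(X,-mK_X)=0$ for $m\ge0$, the anticanonical ring of a $T$-equivariant deformation of $X$ over an Artin ring is a flat deformation of $R(X)$. Conversely, a deformation of $(R(X),\Omega)$ gives a deformation of $\Proj R(X)$, together with an identification of $\OO(1)$ with the relative anticanonical bundle. These constructions are mutually inverse. So the stack has tangent space $H^1(X,T_X)^T$, and its obstructions lie in $H^2(X,T_X)$.

Now $T_X=\Omega_X^{n-1}\otimes K_X^{-1}$. Nakano's vanishing theorem \cite{Na}, applied over Stein open subsets of $Y$, gives $R^2\pi_*T_X=0$. Hence $H^2(X,T_X)=0$, and the stack is smooth at $X$. Luna's slice theorem \cite{Lu73} gives the local model and normality. It also matches nearby K-polystable points with closed orbits in $H^1(X,T_X)^T$. All orbits near the origin in a representation of a reductive group are closed exactly when the identity component acts trivially.
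\end{proof}

\noindent{\it Remark 5.1.}
Let $T$ be the torus generated by $\xi$. By \cite{SZ,EZ}, a complete smooth shrinking gradient \kr soliton with data $(h,\xi)$ gives a point of $\MM(h,\xi)$, and this point determines it up to holomorphic isometry. The proofs above are algebraic. They neither use nor establish the existence of a soliton metric on every K-polystable fibration. We also do not construct a \wpm current representing $\lambda$ for noncompact solitons. Theorem~\ref{main} shows that this class has the positivity such a metric would require.

\begin{thebibliography}{99}

\bibitem{Al} J. Alper, Good moduli spaces for Artin stacks. {\em Ann. Inst. Fourier} {\bf 63} (2013).

\bibitem{ABHX} J. Alper, H. Blum, D. Halpern-Leistner and C. Xu, Reductivity of the automorphism group of K-polystable Fano varieties. {\em Invent. Math.} {\bf 222} (2020).

\bibitem{AHH} J. Alper, D. Halpern-Leistner and J. Heinloth, Existence of moduli spaces for algebraic stacks. {\em Invent. Math.} {\bf 234} (2023).

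\bibitem{Am} F. Ambro, Shokurov's boundary property. {\em J. Differential Geom.} {\bf 67} (2004).

\bibitem{AJL} V. Apostolov, S. Jubert and A. Lahdili, Weighted K-stability and coercivity with applications to extremal K\"ahler and Sasaki manifolds. {\em Geom. Topol.} {\bf 27} (2023).

\bibitem{ALL} V. Apostolov, A. Lahdili and E. Legendre, From K\"ahler Ricci solitons to Calabi-Yau K\"ahler cones. In {\em Real and Complex Geometry}, Springer, 2025, 1--40.

\bibitem{BCCD} R. Bamler, C. Cifarelli, R. Conlon and A. Deruelle, A new complete two-dimensional shrinking gradient K\"ahler-Ricci soliton. {\em Geom. Funct. Anal.} {\bf 34} (2024).

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type. {\em J. Amer. Math. Soc.} {\bf 23} (2010).

\bibitem{BHLX} H. Blum, D. Halpern-Leistner, Y. Liu and C. Xu, On properness of K-moduli spaces and optimal degenerations of Fano varieties. {\em Selecta Math.} {\bf 27} (2021).

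\bibitem{BJ} H. Blum and M. Jonsson, Thresholds, valuations, and K-stability. {\em Adv. Math.} {\bf 365} (2020).

\bibitem{BL} H. Blum and Y. Liu, Openness of uniform K-stability in families of $\Q$-Fano varieties. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 55} (2022).

\bibitem{BLXZ} H. Blum, Y. Liu, C. Xu and Z. Zhuang, The existence of the K\"ahler-Ricci soliton degeneration. {\em Forum Math. Pi} {\bf 11} (2023).

\bibitem{BLZ} H. Blum, Y. Liu and C. Zhou, Optimal destabilization of K-unstable Fano varieties via stability thresholds. {\em Geom. Topol.} {\bf 26} (2022).

\bibitem{BC} S. Boucksom and H. Chen, Okounkov bodies of filtered linear series. {\em Compos. Math.} {\bf 147} (2011).

\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension. {\em J. Algebraic Geom.} {\bf 22} (2013).

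\bibitem{CSZ} H.-D. Cao, X. Sun and Y. Zhang, A Weil-Petersson type metric on the space of Fano K\"ahler-Ricci solitons. arXiv:2210.15627.

\bibitem{CP} G. Codogni and Z. Patakfalvi, Positivity of the CM line bundle for families of K-stable klt Fano varieties. {\em Invent. Math.} {\bf 223} (2021).

\bibitem{El} R. Elkik, Singularit\'es rationnelles et d\'eformations. {\em Invent. Math.} {\bf 47} (1978).

\bibitem{EZ} C. Esparza and J. Zhang, A Matsushima theorem, uniqueness and K-polystability for K\"ahler-Ricci shrinkers. arXiv:2610.03592.

\bibitem{FIK} M. Feldman, T. Ilmanen and D. Knopf, Rotationally symmetric shrinking and expanding gradient K\"ahler-Ricci solitons. {\em J. Differential Geom.} {\bf 65} (2003).

\bibitem{FS} A. Fujiki and G. Schumacher, The moduli space of extremal compact K\"ahler manifolds and generalized Weil-Petersson metrics. {\em Publ. Res. Inst. Math. Sci.} {\bf 26} (1990).

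\bibitem{Fu} A. Futaki, On coupled K\"ahler-Einstein metrics and weighted solitons on Fano manifolds. arXiv:2605.08789.

\bibitem{HS} M. Haiman and B. Sturmfels, Multigraded Hilbert schemes. {\em J. Algebraic Geom.} {\bf 13} (2004).

\bibitem{HZ} M. Hallgren and J. Zhang, Singular K\"ahler-Ricci shrinkers and polarized Fano fibrations. arXiv:2605.25213.

\bibitem{HQZ} J. Han, L. Qi and Z. Zhuang, Boundedness in general type MMP. Preprint, 2025.

\bibitem{In} E. Inoue, The moduli space of Fano manifolds with K\"ahler-Ricci solitons. {\em Adv. Math.} {\bf 357} (2019).

\bibitem{KK} K. Kaveh and A. Khovanskii, Newton-Okounkov bodies, semigroups of integral points, graded algebras and intersection theory. {\em Ann. of Math.} {\bf 176} (2012).

\bibitem{KnM} F. Knudsen and D. Mumford, The projectivity of the moduli space of stable curves I. {\em Math. Scand.} {\bf 39} (1976).

\bibitem{Ko} J. Koll\'ar, Projectivity of complete moduli. {\em J. Differential Geom.} {\bf 32} (1990).

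\bibitem{KM} J. Koll\'ar and S. Mori, {\em Birational Geometry of Algebraic Varieties}. Cambridge Univ. Press, 1998.

\bibitem{Li} C. Li, Notes on weighted K\"ahler-Ricci solitons and application to Ricci-flat K\"ahler cone metrics. arXiv:2107.02088.

\bibitem{LWX} C. Li, X. Wang and C. Xu, Algebraicity of the metric tangent cones and equivariant K-stability. {\em J. Amer. Math. Soc.} {\bf 34} (2021).

\bibitem{LX} C. Li and C. Xu, Stability of valuations and Koll\'ar components. {\em J. Eur. Math. Soc.} {\bf 22} (2020).

\bibitem{LXZ} Y. Liu, C. Xu and Z. Zhuang, Finite generation for valuations computing stability thresholds and applications to K-stability. {\em Ann. of Math.} {\bf 196} (2022).

\bibitem{Lu73} D. Luna, Slices \'etales. {\em M\'em. Soc. Math. France} {\bf 33} (1973).

\bibitem{Lu75} D. Luna, Adh\'erences d'orbite et invariants. {\em Invent. Math.} {\bf 29} (1975).

\bibitem{Na} S. Nakano, Vanishing theorems for weakly 1-complete manifolds II. {\em Publ. Res. Inst. Math. Sci.} {\bf 10} (1974).

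\bibitem{Od24} Y. Odaka, Compact moduli of Calabi-Yau cones and Sasaki-Einstein spaces. Preprint, 2024.

\bibitem{Od25} Y. Odaka, On Sun-Zhang's theory of Fano fibrations: weighted volumes, moduli and bubbling Fano fibrations. arXiv:2506.14671.

\bibitem{SZ} S. Sun and J. Zhang, K\"ahler-Ricci shrinkers and Fano fibrations. arXiv:2410.09661.

\bibitem{Xu} C. Xu, {\em K-stability of Fano Varieties}. Cambridge Univ. Press, 2025.

\bibitem{XZ20} C. Xu and Z. Zhuang, On positivity of the CM line bundle on K-moduli spaces. {\em Ann. of Math.} {\bf 192} (2020).

\bibitem{XZ24} C. Xu and Z. Zhuang, Boundedness of log Fano cone singularities and discreteness of local volumes. arXiv:2404.17134.

\bibitem{Zh26} J. Zhang, Some uniform estimates for K\"ahler-Ricci shrinkers. arXiv:2608.30779.

\bibitem{Zhu} Z. Zhuang, Equivariant K-stability and optimal destabilization. {\em Invent. Math.} {\bf 226} (2021).

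\end{thebibliography}
\end{document}
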